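\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Ass}{Assumption}
\theoremstyle{definition}
\newtheorem{Rem}[The]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\Pb}{\overline{\mathbb{P}}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\sc\Large On the Flux of the Fleming--Viot Particle System with Drift}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The Fleming--Viot system with drift consists of $N$ Brownian particles on the half-line, with drift $-1$, each of which jumps onto another one when it hits the origin. The mean number of jumps per particle and per unit time is called the flux. Brunet and Derrida predicted that it exceeds its large population limit by an amount of order $1/\log^2N$. We prove that the flux equals
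\[
\frac12+\frac{\pi^2}{2\log^2N}-\frac{3\pi^2\log\log N}{\log^3N}
+O\Big(\frac{\log\log\log N}{\log^3N}\Big),
\]
which confirms the prediction and identifies the next term. The flux is the decay rate of an Adaptive Multilevel Splitting estimator, which we study through a linear and a logarithmic martingale.
\end{abstract}

\tableofcontents

\section{Introduction}

This article determines how the absorption rate of a Fleming--Viot particle system depends on the number of particles, in the basic example where the underlying process has infinitely many quasi-stationary distributions. These systems were studied by Burdzy, Ho{\l}yst and March~\cite{bhm} as a way to simulate a Markov process conditioned on survival. One runs $N$ copies of the process, and an absorbed copy restarts from the position of another one. The number of absorptions per particle and per unit time, or \emph{flux}, then estimates the decay rate of the survival probability. For related systems with a bounded killing rate and a spectral gap, the bias is of order $1/N$, see~\cite{rousset}.\medskip

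Our example is Brownian motion with drift $-1$, absorbed at the origin. Its quasi-stationary distributions have decay rates filling $(0,1/2]$, and they play the role of the travelling waves of the Fisher--KPP equation~\cite{gj}. Tough~\cite{tough} proved that the stationary particle system selects the one with rate $1/2$ as $N\to\infty$. Recently, Brunet and Derrida~\cite{bd26} applied the cutoff approximation of~\cite{bd97} to this model in order to predict the leading correction to the flux. In our normalization this correction is $\pi^2/(2\log^2N)$. We are not aware of any rigorous rate of convergence.\medskip

More is known for fronts with a prescribed branching rate. The $1/\log^2N$ correction to the speed was established by B\'erard and Gou\'er\'e~\cite{bg} for branching random walks with selection, and by Mueller, Mytnik and Quastel~\cite{mmq} for the noisy Fisher--KPP equation, in the latter case with an error $O(\log\log N/\log^3N)$. Brunet, Derrida, Mueller and Munier~\cite{bdmm} argued that the next term is obtained by replacing $\log N$ with
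\[
\ell_N:=\log N+3\log\log N .
\]
This length appears rigorously, on the time scale $\log^3N$, in the works of Berestycki, Berestycki and Schweinsberg~\cite{bbs} and of Maillard~\cite{maillard} on branching Brownian motion. These proofs rely on the branching property or on monotone comparisons. In a Fleming--Viot system, by contrast, the branching rate is the unknown itself, and moving particles to the right slows the branching down.\medskip

We show that the flux is $\frac12+\pi^2/(2\ell_N^2)$ up to an error $O(\log\log\log N/\log^3N)$. The result holds for any initial configuration, and time goes to infinity before $N$ does.\medskip

C\'erou, Delyon, Guyader and Rousset~\cite{ams} observed that Adaptive Multilevel Splitting (AMS) becomes a Fleming--Viot system when trajectories are indexed by levels. They used this to transfer limit theorems from the latter to the former, as we do in Corollary~\ref{cor:ams}. The flux of our system is the typical decay rate of the estimator that they study, whose mean is known exactly, whatever the branching rate may be. The gap between the two comes from rare excursions of single particles beyond $\ell_N$. To measure it, we give exponential weights to the particles, as in the Bayesian bootstrap~\cite{rubin} and in the random volumes of nested sampling~\cite{skilling}. This produces an exact martingale for the logarithm of the estimator. The sine test functions that we insert in these martingales are those of~\cite{bd97,bbs}.\medskip

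Section~\ref{sec:main} describes the particle system and states Theorem~\ref{th:main}, with its consequence for AMS. Section~\ref{sec:split} introduces the two martingales and reduces the theorem to two estimates on the shape of the population. These estimates and the auxiliary lemmas are proved in the appendices.

\section{Setting, particle system, and main result}\label{sec:main}

\subsection{Setting}\label{sec:setting}

The configuration $X_t=(X^1_t,\dots,X^N_t)$ starts from an arbitrary point of $(0,\infty)^N$. The particles move independently with generator
\[
\cL:=\tfrac12\partial_x^2-\partial_x .
\]
When one of them hits $0$, it jumps to the position of one of the $N-1$ others, chosen uniformly. We call this a branching, and $J_t$ is the number of branchings in $[0,t]$. Almost surely, no two particles hit $0$ together and $J_t$ is finite (see~\cite{tough}, or Remark~\ref{rem:expl}). The lower and upper fluxes are
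\[
\underline q_N:=\liminf_{t\to\infty}\frac{\E[J_t]}{Nt},\qquad
\overline q_N:=\limsup_{t\to\infty}\frac{\E[J_t]}{Nt}.
\]

Throughout, $L:=\log N$ and $N$ is assumed large. Unless otherwise stated, $c$ and $C$ are positive absolute constants that may change from line to line. For $\ell>0$ we set
\[
\delta_\ell:=\frac{\pi^2}{2\ell^2},\qquad \lambda_\ell:=\frac12+\delta_\ell ,
\]
so that $\lambda_\ell$ is the principal Dirichlet eigenvalue of $-\cL$ on $(0,\ell)$.

\subsection{Main result}

\begin{The}\label{th:main}
There are constants $C$ and $N_0$ such that, for all $N\ge N_0$ and all initial configurations,
\[
\lambda_{\ell_N}-\frac{\pi^2\log\log\log N+C}{\log^3N}
\ \le\ \underline q_N\ \le\ \overline q_N\ \le\
\lambda_{\ell_N}+\frac{C}{\log^3N}.
\]
In particular, both fluxes are equal to
\begin{equation}\label{eq:exp}
\frac12+\frac{\pi^2}{2\log^2N}-\frac{3\pi^2\log\log N}{\log^3N}
+O\Big(\frac{\log\log\log N}{\log^3N}\Big).
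\end{equation}
\end{The}

By scaling, a drift $-v$ and a variance $\sigma^2$ multiply the flux by $v^2/\sigma^2$. We expect that the triple logarithm can be removed, but we do not prove it. The steady state is covered as well.

\begin{Cor}
For $N\ge N_0$ and any stationary distribution $\mu$ of the particle system, $\E_\mu[J_1]/N$ satisfies the bounds of Theorem~\ref{th:main}.
\end{Cor}

\begin{proof}
By the ergodic theorem, $J_n/n$ has an almost sure limit $\bar J\in[0,\infty]$, with $\E_\mu[\bar J]=\E_\mu[J_1]$. Fatou's lemma under each $\P_x$ gives the upper bound. Hence the convergence also holds in $L^1$, so that $\E_x[J_n]/n\to\E_x[\bar J]$ in $L^1(\mu)$. This gives the lower bound.
\end{proof}

\subsection{Application to Adaptive Multilevel Splitting}

Let $Y$ be a continuous strong Markov process, $\xi$ a continuous level function and $A$ a closed set. Write $S_t:=\inf\{s:\xi(Y_s)>t\}$, and let $S_A$ be the hitting time of $A$. The last particle AMS algorithm estimates $p_t:=\P(S_t<S_A)$ with $N$ trajectories, each run until it hits $A$. The score of a trajectory is the highest level that it reaches. At each iteration the trajectory with the smallest score $\tau$ is discarded. It is replaced by a uniformly chosen other one, copied up to its time $S_\tau$ and continued independently. If $J_t$ counts the iterations with $\tau\le t$, the estimator is
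\begin{equation}\label{eq:pN}
p^N_t:=(1-1/N)^{J_t}.
\end{equation}

\begin{Ass}\label{ass}
The set $A$ is $\{\phi\le0\}$ for a continuous function $\phi$. From any starting point, $\xi(Y_s)$ increases strictly to infinity, and $\phi(Y_s)+\xi(Y_s)$ is a local martingale with bracket $\xi(Y_s)-\xi(Y_0)$. The initial point satisfies $\xi=0$ and $\phi>0$.
\end{Ass}

The simplest instance is $Y_s=(s,x+W_s-s)$, with $W$ a Brownian motion and time as the level. Another one is a stochastic volatility model for a martingale price, where $2\phi$ is the log-price and $4\xi$ the integrated variance.

\begin{Cor}\label{cor:ams}
Under Assumption~\ref{ass}, $-t^{-1}\log p_t\to1/2$, whereas the lower and upper limits of $-t^{-1}\E[\log p^N_t]$ as $t\to\infty$ are both given by~\eqref{eq:exp}.
\end{Cor}

Thus, although $p_t^N$ is unbiased, an accuracy $\eta$ on the decay rate requires $\log N\sim\pi/\sqrt{2\eta}$. In the idealized setting of~\cite{ghm}, where $J_t$ is a Poisson variable, $N$ of order $1/\eta$ is enough.

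\section{Splitting estimators and the cutoff}\label{sec:split}

\subsection{Level-indexed processes and linear martingales}

Let us first recall the correspondence of~\cite{ams}, in the form that we need.

\begin{Lem}\label{lem:ams}
Under Assumption~\ref{ass}, let $X^i_t$ be the value of $\phi$ when the $i$-th AMS trajectory, taken after $J_t$ iterations, first enters $\{\xi>t\}$. Then $(X,J)$ is the particle system of Section~\ref{sec:setting}.
\end{Lem}

\begin{proof}
By the Dambis--Dubins--Schwarz theorem, the level-indexed process $t\mapsto\phi(Y_{S_t})$ is a Brownian motion with drift $-1$, whatever the starting state. The score of a trajectory is the time at which this process hits $0$. So the discarded trajectory is the first one to be absorbed. By the strong Markov property, its replacement restarts at that level from the position of a uniformly chosen survivor.
\end{proof}

Corollary~\ref{cor:ams} follows from this lemma, Theorem~\ref{th:main}, and the law of the hitting time of $0$. Conversely, taking time as the level, our particle system is always a splitting algorithm, with estimator~\eqref{eq:pN}. We set
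\[
m_t:=e^{t/2}p^N_t,\qquad \Sigma_t(f):=\sum_{i=1}^Nf(X^i_t),\qquad X^*_t:=\max_iX^i_t .
\]
The next lemma is the martingale behind the unbiasedness of splitting estimators, see~\cite{vill,clt}.

\begin{Lem}\label{lem:lin}
Let $H_t(x)$ be continuous, with $H_t(0)=0$. Suppose that it is $C^{1,2}$ on each side of a fixed point $\ell$, and that $\partial_xH_t(\ell+)\ge\partial_xH_t(\ell-)$. Then
\[
m_t\Sigma_t(H_t)=\Sigma_0(H_0)+\int_0^tm_u\Sigma_u\big((\partial_u+\cL+\tfrac12)H_u\big)\,du+K_t+M_t .
\]
Here $K$ is nondecreasing. It grows only when a particle is at $\ell$, and it vanishes if $\partial_xH$ is continuous. The process $M$ is a local martingale whose continuous part has bracket $\int_0^tm_u^2\Sigma_u((\partial_xH_u)^2)\,du$. Its jump at a branching time $u$ is centered, with conditional variance at most $m_{u-}^2\Sigma_{u-}(H_u^2)/(N-1)$.
\end{Lem}

\begin{proof}
Between branchings this is the It\^o--Tanaka formula. At a branching the absorbed particle contributes $0$, so $\Sigma(H)$ increases by $H(X^j)$, with $j$ uniform among the $N-1$ others. On average it is multiplied by $N/(N-1)$, which compensates the jump of $m$.
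\end{proof}

Write $\ee(x):=e^x$, and note that
\begin{equation}\label{eq:tilt}
(\cL+\tfrac12)(\ee g)=\tfrac12\,\ee g''.
\end{equation}
The principal eigenfunction on $(0,\ell)$ is therefore
\[
w_\ell:=\ee s_\ell,\qquad s_\ell(x):=\frac\ell\pi\sin\Big(\frac{\pi x}{\ell}\Big)\un_{x<\ell}.
\]
The function $s_\ell$ increases with $\ell$, and on $[0,\ell]$ one has
\begin{equation}\label{eq:sine}
\tfrac2\pi\min(x,\ell-x)\le s_\ell(x)\le\min(x,\ell-x).
\end{equation}

\subsection{Random weights and a logarithmic martingale}

The logarithm of $\Sigma_t(f)$ does not have a constant mean jump. Random weights repair this. Let $\cE_1,\dots,\cE_N$ be independent standard exponential variables, and let $\bE$ be the expectation over them alone.

\begin{Lem}\label{lem:log}
Let $f$ be bounded, $C^1$ and piecewise $C^2$, with $f(0)=0$ and $f>0$ on $(0,\infty)$. For a configuration $x$, put $\Theta:=\sum_i\cE_if(x_i)$ and
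\[
F(x):=\bE[\log\Theta],\qquad
D(x):=\bE\Big[-\sum_i\frac{\cE_i\,\cL f(x_i)}{\Theta}+\frac12\sum_i\frac{\cE_i^2f'(x_i)^2}{\Theta^2}\Big].
\]
Then $F(X_t)-\frac{J_t}{N-1}+\int_0^tD(X_u)\,du$ is a local martingale.
\end{Lem}

\begin{proof}
As long as three of the $f(x_i)$ are positive, $F$ is a $C^2$ function of them, by dominated convergence. It\^o's formula then gives the drift $-D$ between branchings.

Suppose that particle $k$ is absorbed. Just before the jump, $\Theta=\sum_{i\ne k}\cE_if(x_i)$. Just after, the weight $\cE_k$ is added to that of a uniformly chosen $j\neq k$. Since $\cE_j+\cE_k$ has density $ue^{-u}$, the new vector of $N-1$ weights has density $G/(N-1)$ with respect to the old one, where $G:=\sum_{i\ne k}\cE_i$. Moreover $\Theta/G$ is independent of $G$, which has the Gamma law of parameter $N-1$. The mean jump of $F$ is thus
\[
\bE\Big[\Big(\frac G{N-1}-1\Big)\log G\Big]=\frac1{N-1},
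\]
by an integration by parts.
\end{proof}

\subsection{Two estimates on the shape of the population}

All our estimates are averaged over time. Let $\vartheta_t$ be the time shift, which resets $J$ to $0$ and $m$ to $1$. For a nonnegative functional $\Phi$ of the trajectory, define
\[
\Eb[\Phi]:=\limsup_{T\to\infty}\frac1T\int_0^T\E[\Phi\circ\vartheta_t]\,dt,\qquad \Pb(\mathcal A):=\Eb[\un_{\mathcal A}].
\]
Both are subadditive, and $\Pb$ is invariant under shifts. By the Markov property, if $\E_x[\Phi]\le\Psi(x)$ for all $x$, then $\Eb[\Phi]\le\Eb[\Psi(X_0)]$.

We call an event \emph{negligible} if, for some $a>0$ and all large $N$, its $\Pb$-probability is at most $N^{-a}$, uniformly in the initial configuration. The exponent $a$ may depend on the parameters $\eps$ and $\kappa$ below. A union of $L^C$ shifts of a negligible event is negligible.

\begin{Pro}[Bulk]\label{pro:bulk}
There is an absolute constant $c_1>0$ with the following property. For $\kappa\in(0,1/4]$, let $\ell=(1-\kappa)L$ and $B_t:=m_t\Sigma_t(w_\ell)$. Then, outside a negligible event,
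\begin{equation}\label{eq:bulk}
c_1B_0\le NL^3\,m_{L^2}\le B_{L^2}/c_1 .
\end{equation}
\end{Pro}

\begin{Pro}[Tip]\label{pro:tip}
One has $\Pb\big(X^*_0\ge\ell_N+\log\log L\big)\le CL^{-3}$.
\end{Pro}

The proofs are in Appendices~\ref{app:bulk} and~\ref{app:tip}. To see where $\ell_N$ comes from, think of a population with density $Ne^{-x}s_\ell(x)$ and $\ell$ close to $L$. Its total weight $\Sigma(w_\ell)$ is of order $NL^3$, while one particle near $\ell$ weighs about $e^\ell$. Single particles start to matter when $e^\ell=NL^3$, that is, at $\ell=\ell_N$.

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:proof}

We use the test functions $f_\ell$ of Lemma~\ref{lem:f}. We also use the function $\psi(x)=(1-e^{-x})^2$, the constant $v_0=1/208$ and the variable $V$ of Lemma~\ref{lem:V}. The latter is the smallest of the averages of $\psi$ over three fixed blocks of particles, so that $\Sigma(\psi)\ge NV$.\medskip

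{\sc Step 1:} Upper bound.\medskip

Define $\ell'$ by $600\,e^{\ell'}=c_1NL^3$, so that $\ell'=\ell_N+O(1)$. Take $f=f_{\ell'}$ in Lemma~\ref{lem:log}, and put $r:=(\cL+\lambda_{\ell'})f\ge0$. Then
\begin{equation}\label{eq:D}
D=\lambda_{\ell'}-\sum_ir(x_i)\,\bE\Big[\frac{\cE_i}\Theta\Big]
+\frac12\sum_if'(x_i)^2\,\bE\Big[\frac{\cE_i^2}{\Theta^2}\Big].
\end{equation}

Suppose first that $\Sigma(f)\ge600\,e^{\ell'}$. Since $f\le e^{\ell'}$ and $(f')^2\le100\,e^{\ell'}r$, Lemma~\ref{lem:weights} gives
\[
D-\lambda_{\ell'}\le-\frac{\Sigma(r)}{2\Sigma(f)}+\frac83\cdot\frac{100\,e^{\ell'}\Sigma(r)}{\Sigma(f)^2}\le0 .
\]

For a general configuration we use $(f')^2\le C(1+f^2)$ and $\sum_i\cE_i^2f(x_i)^2\le\Theta^2$. With Lemma~\ref{lem:weights}, they bound the last term of~\eqref{eq:D} by $C+CN\bE[\Theta^{-2}]$. Recall that $f\ge\sqrt\psi/2\ge\psi/2$. If $V>v_0$, Lemma~\ref{lem:weights} applied to the numbers $\psi(x_i)$ yields $\bE[\Theta^{-2}]\le CN^{-2}$. In any case, each of the three blocks contains a particle with $f\ge\sqrt V/2$. Hence $\Theta$ dominates $\sqrt V/2$ times a Gamma variable of parameter $3$, and $\bE[\Theta^{-2}]\le2/V$. Altogether,
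\begin{equation}\label{eq:Dbound}
D\le\lambda_{\ell'}+C\,\un\{\Sigma(f)<c_1NL^3\}+CNV^{-1}\un\{V\le v_0\}.
\end{equation}

Now $f\ge w_{3L/4}$. By Proposition~\ref{pro:bulk} with $\kappa=1/4$ and shift invariance, the first event in~\eqref{eq:Dbound} is negligible. By Lemma~\ref{lem:V}, the last term has an exponentially small time average. Finally, $F\le\log(Ne^{\ell'})$ by Jensen's inequality. Localizing the martingale of Lemma~\ref{lem:log} and using monotone convergence, we obtain, for some $a>0$,
\[
\limsup_{T\to\infty}\frac{\E[J_T]}{(N-1)T}\le\lambda_{\ell'}+N^{-a}\le\lambda_{\ell_N}+CL^{-3}.
\]

{\sc Step 2:} Lower bound.\medskip

Let $y:=\ell_N+\log\log L$, $\omega:=\pi/(y+1)$ and $\alpha:=\omega\cot\omega\in(0,1)$. Define $f=w_{y+1}$ on $[0,y]$, and $f(x)=f(y)e^{(1-\alpha)(x-y)}$ for $x\ge y$. This function is $C^1$, and $f\ge\psi/2$ by~\eqref{eq:sine}. By~\eqref{eq:tilt}, the ratio $\cL f/f$ equals $-\lambda_{y+1}$ below $y$ and $(\alpha^2-1)/2\le0$ above $y$. Consequently
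\[
\rho_t:=\frac{\Sigma_t(\cL f)}{\Sigma_t(f)}\le-\lambda_{y+1}+\un\{X^*_t\ge y\}.
\]
By Lemma~\ref{lem:lin}, $p^N_t\Sigma_t(f)\exp(-\int_0^t\rho_u\,du)$ is a positive local martingale. Jensen's inequality and $\log\frac N{N-1}\le\frac1{N-1}$ then give
\[
\frac{\E[J_T]}{N-1}\ge\lambda_{y+1}T-\int_0^T\P(X^*_t\ge y)\,dt+\E[\log\Sigma_T(f)]-\log\Sigma_0(f).
\]
By Lemma~\ref{lem:V}, $\E[\log\Sigma_T(f)]\ge-\log\E[V_T^{-1}]\ge-O(\log T)$ as $T\to\infty$. Hence Proposition~\ref{pro:tip} yields
\[
\underline q_N\ge(1-1/N)\big(\lambda_{y+1}-CL^{-3}\big).
\]
It remains to note that $\lambda_{y+1}\ge\lambda_{\ell_N}-\pi^2(1+\log\log L)L^{-3}$. Expanding $\lambda_{\ell_N}$ gives~\eqref{eq:exp}.\qed

\begin{Rem}\label{rem:expl}
Inequalities~\eqref{eq:Dbound} and~\eqref{eq:Vdrift} are valid up to the $j$-th branching time $\tau_j$. They bound $\E[J_{t\wedge\tau_j}]$ uniformly in $j$, so they also show that there is no explosion when $N$ is large.
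\end{Rem}

\appendix

\section{Preliminaries on test functions and weights}

\begin{Lem}\label{lem:f}
For each $\ell\ge4$ there is a nondecreasing function $f_\ell$, which is $C^1$, piecewise $C^2$ and vanishes at $0$, such that
\[
(\cL+\lambda_\ell)f_\ell\ge\frac{(f_\ell')^2}{100\,e^\ell},\qquad
\frac{\sqrt\psi}2\le f_\ell\le e^\ell,\qquad f_\ell'\le C(1+f_\ell),
\]
and $f_\ell\ge w_\ell$ on $[0,\ell-2]$.
\end{Lem}

\begin{proof}
On $[0,\ell]$ let $g(x):=s_\ell(x)+\frac12(e^{(x-\ell)/2}-e^{-\ell/2})$. By~\eqref{eq:sine}, $g+g'>0$ on $[0,\ell-2]$, while $g+g'\le-1/4$ at $\ell$. So $(\ee g)'$ has a first zero $x_*\in(\ell-2,\ell)$. Set $f_\ell:=\ee g$ on $[0,x_*]$, and extend it by a constant.

The first inequality is clear beyond $x_*$. Below $x_*$, with $z=\ell-x$, formula~\eqref{eq:tilt} gives
\[
(\cL+\lambda_\ell)f_\ell\ge\tfrac1{16}e^{x-z/2},\qquad |f_\ell'|\le e^x(z+2).
\]
The inequality follows because $16e^{-z/2}(z+2)^2\le100$. Next, $f_\ell\le e^\ell e^{-z}(z+\frac12)\le e^\ell$. By monotonicity, $f_\ell\ge\frac2\pi\min(x,1)\ge\sqrt\psi/2$. Finally $f'_\ell\le f_\ell+\frac54e^x$ on $[0,x_*]$, and $e^x\le Cf_\ell$ on $[1,x_*]$.
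\end{proof}

Let $P^\ell_u$ be the semigroup of standard Brownian motion killed outside $(0,\ell)$, and let $k^\ell_u$ be its kernel.

\begin{Lem}\label{lem:heat}
For $L/2\le\ell\le2L$ and $x,y\in[0,\ell]$,
\begin{equation}\label{eq:heat}
cL^{-3}s_\ell(x)s_\ell(y)\le k^\ell_{L^2}(x,y)\le CL^{-3}s_\ell(x)s_\ell(y).
\end{equation}
For all $u>0$ and $y\le\ell/2$, one has $|\partial_xk^\ell_u(\ell,y)|\le CyL^{-3}$. If $\chi$ is smooth with compact support in $(0,\ell)$, then $\|\partial_xP^\ell_u\chi\|_\infty\le\|\chi'\|_\infty$.
\end{Lem}

\begin{proof}
We have $k^\ell_u(x,y)=\frac2\ell\sum_{n\ge1}e^{-n^2\delta_\ell u}\sin\frac{n\pi x}\ell\sin\frac{n\pi y}\ell$. Use $|\sin n\theta|\le n\sin\theta$ on $[0,\pi]$ and $\sum_{n\ge2}n^2e^{-(n^2-1)\pi^2/8}<1/2$. For $u=L^2\ge\ell^2/4$, the terms $n\geq2$ then sum to at most half of the first one, which gives~\eqref{eq:heat}.

Next, $\partial_x\partial_yk^1_u(1,y)$ is bounded for $u>0$ and $y\le1/2$. This follows from the method of images if $u\le1$, and from the series otherwise. As $\partial_xk^1_u(1,0)=0$, the second claim follows by scaling. For the last one, $\partial_xP^\ell_u\chi$ is the Neumann heat flow of $\chi'$.
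\end{proof}

\begin{Lem}\label{lem:weights}
Let $a_i\ge0$ have sum $a>0$, and let $\Theta=\sum_i\cE_ia_i$. Then
\[
\bE[\cE_i/\Theta]\ge\frac1{2a},\qquad \bE[\cE_i^2/\Theta^2]\le2\,\bE[\Theta^{-2}].
\]
If $\max_ia_i\le a/4$, then $\bE[\Theta^{-2}]\le8/(3a^2)$.
\end{Lem}

\begin{proof}
Biasing by $\cE_i$, respectively by $\cE_i^2/2$, adds one, respectively two, independent exponential variables to $\cE_i$. This gives the second bound. With Jensen's inequality it also gives $\bE[\cE_i/\Theta]\ge1/(a+a_i)$. If $a_i\le a/4$, concavity yields $\log(1+ua_i)\ge(4a_i/a)\log(1+ua/4)$. Hence
\[
\bE[\Theta^{-2}]=\int_0^\infty\frac{u\,du}{\prod_i(1+ua_i)}\le\int_0^\infty\frac{u\,du}{(1+ua/4)^4}=\frac8{3a^2}.\qedhere
\]
\end{proof}

\section{A priori estimates}

The first lemma keeps the population away from the origin. It is a comparison with a Bessel process, in the spirit of~\cite{bbf}. Split $\{1,\dots,N\}$ into three blocks $I$ of size at least $N/4$, and set
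\[
V^I_t:=\frac1{|I|}\sum_{i\in I}\psi(X^i_t),\qquad V_t:=\min_IV^I_t .
\]

\begin{Lem}\label{lem:V}
One has $\E[V_T^{-1}]=O(T)$ as $T\to\infty$, and $\Eb[V_0^{-3}]\le C$. Moreover, with $v_0=1/208$,
\[
\Eb\big[V_0^{-1}\un\{V_0\le v_0\}\big]+\Pb\Big(\inf_{t\le2L^2}V_t\le v_0\Big)\le e^{-cN}.
\]
\end{Lem}

\begin{proof}
With $z=1-e^{-x}$, we find $\cL\psi=1-5z+4z^2\ge\frac12-13\psi$ and $(\psi')^2\le4\psi$. Branchings can only increase $v:=V^I$. For $1\le k\le N/32-1$, the drift of $v^{-k}$ between branchings is at most
\begin{equation}\label{eq:Vdrift}
-kv^{-k-1}\Big(\frac12-13v-\frac{2(k+1)}{|I|}\Big)\le-\frac k8v^{-k-1}+13k\cdot104^k .
\end{equation}
The case $k=1$ gives the first claim. In general~\eqref{eq:Vdrift} gives $\Eb[(V_0^I)^{-k-1}]\le104^{k+1}$. By optional stopping, it also gives
\[
\P_x\Big(\inf_{t\le2L^2}V^I_t\le v_0\Big)\le v_0^k\big((V^I_0)^{-k}+26k\,104^kL^2\big).
\]
Since $104\,v_0=1/2$, the other claims follow by taking $k=2$ and $k=\lfloor N/32\rfloor-1$.
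\end{proof}

Next we show that the estimator cannot drop quickly.

\begin{Lem}\label{lem:mass}
Let $\eps\in(0,1/2)$. Outside a negligible event, $m_t\ge N^{-\eps}m_s$ for all $0\le s\le t\le2L^2$. In particular $J_{2L^2}\le N(L^2+L)$.
\end{Lem}

\begin{proof}
Take $f=f_\ell$ with $\ell=\eps L/2$, so that $f$ and $f'$ are at most $CN^{1/4}$. Let $\sigma$ be the minimum of $2L^2$, of the first time at which $V\le v_0$, and of the first time at which $J\ge NL^3$. We may assume $V_0>v_0$. Up to time $\sigma$ we then have $\Sigma(f)\ge Nv_0/2$. Hence $a_j:=f(X^j)/\Sigma(f)\le CN^{-3/4}$, and $\Sigma((f')^2)/\Sigma(f)^2\le CN^{-1/2}$.

Consider $\Lambda_t:=\log(m_t\Sigma_t(f))+\delta_\ell t$. Between branchings, its drift is at least $-CN^{-1/2}$ and its bracket grows at rate at most $CN^{-1/2}$. At a branching it jumps by $\log(1+a_j)-\log\frac N{N-1}$. This jump is $O(N^{-3/4})$, and its conditional mean is at least $-\sum_ja_j^2/(2(N-1))\ge-CN^{-7/4}$.

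On $[0,\sigma]$, $\Lambda$ is therefore the sum of a nondecreasing process, of a term $O(L^3N^{-1/2})$, and of a martingale with variance $O(L^3N^{-1/2})$. By Doob's inequality, outside a negligible event, $\Lambda_t\ge\Lambda_s-1$ for all $s\le t\le\sigma$. Then
\[
\frac{m_t}{m_s}\ge e^{-1-4\pi^2/\eps^2}\,\frac{Nv_0/2}{Ne^{\ell}}\ge N^{-\eps}.
\]
This forces $J_\sigma\le N(L^2+L)<NL^3$. By Lemma~\ref{lem:V}, $\sigma=2L^2$ outside a negligible event.
\end{proof}

The last a priori estimate confines the population to $[0,(1+\eps)L]$.

\begin{Lem}\label{lem:extent}
Let $\eps\in(0,1/2)$. Outside a negligible event, $\Sigma_t(\ee)\le N^{1+\eps}$ and $m_t\le N^{3\eps}$ for all $t\le L^2$.
\end{Lem}

\begin{proof}
In this proof the constants may depend on $\eps$. Let $\theta:=(1+\eps/4)^{-1}$ and
\[
U:=\sum_i(e^{x_i}-1),\qquad \tilde U:=\sum_i(e^{\theta x_i}-1),\qquad W:=U/\tilde U\ge1 .
\]
Note that $U\ge NV$ and $\tilde U\ge\theta NV$.\medskip

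{\sc Step 1:} $W$ is a Lyapunov function.\medskip

Put $a_i:=(e^{x_i}-1)/U$ and $b_i:=(e^{\theta x_i}-1)/\tilde U$. Both $a_i/b_i$ and $b_i$ are increasing functions of $x_i$. Chebyshev's association inequality for the probability vector $(b_i)$ gives
\begin{equation}\label{eq:cheb}
\sum_i(a_i-b_i)b_i\ge0,\qquad\sum_i\frac{a_i-b_i}{1+b_i}\le0 .
\end{equation}
A branching onto particle $j$ multiplies $W$ by $(1+a_j)/(1+b_j)$. By the second inequality, the mean jump of $W$ is nonpositive. Between branchings, the drift of $W$ divided by $W$ equals
\begin{multline*}
-\frac12\Big(1+\frac NU\Big)+\Big(\theta-\frac{\theta^2}2\Big)\Big(1+\frac N{\tilde U}\Big)\\
+\theta^2\sum_i\Big(b_i+\frac1{\tilde U}\Big)^2-\theta\sum_i\Big(a_i+\frac1U\Big)\Big(b_i+\frac1{\tilde U}\Big).
\end{multline*}
Set $\gamma:=(1-\theta)^2/4$. By the first inequality of~\eqref{eq:cheb}, this quantity is at most
\[
-2\gamma+\frac{N+4}{2\tilde U}+\frac N{\tilde U^2}.
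\]
So there is a constant $K$ such that the drift of $W$ is at most $-\gamma W$ when $\tilde U\ge KN$. When $\tilde U\le KN$, we have
\begin{equation}\label{eq:U}
U\le\Big(\sum_ie^{\theta x_i}\Big)^{1/\theta}\le CN^{1+\eps/4},
\end{equation}
whence $W\le CN/V$. In all cases the drift is at most $-\gamma W+CNV^{-3}$, and Lemma~\ref{lem:V} gives $\Eb[W_0]\le CN$.\medskip

{\sc Step 2:} Conclusion.\medskip

Let $\sigma$ be the first time at which $\tilde U\le KN$. Until then $e^{\gamma t}W_t$ is a supermartingale, so $\Pb(\sigma>L^2)\le CNe^{-\gamma L^2}$.

By Lemma~\ref{lem:lin}, $m_tU_t$ is a positive supermartingale, because $(\cL+\frac12)(\ee-1)=-\frac12$. Outside a negligible event, it stays below $N^{\eps/4}m_\sigma U_\sigma$ after time $\sigma$. Combine this with~\eqref{eq:U} at time $\sigma$, and with Lemma~\ref{lem:mass} for $\eps/4$. We get $U_t\le CN^{1+3\eps/4}$ on $[L^2,2L^2]$. The first claim follows by shift invariance.

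Similarly, outside a negligible event, $m_tU_t\le N^\eps U_0\le N^{1+2\eps}$ and $U_t\ge Nv_0$ for all $t\le L^2$. This proves the second claim.
\end{proof}

\section{Proof of Proposition~\ref{pro:bulk}}\label{app:bulk}

Let $\eps:=\kappa/20$. Choose a smooth function $\zeta$ with values in $[0,1]$ and compact support in $(0,\ell/2)$, equal to $1$ on $[1/25,\ell/2-1]$, and such that $|\zeta'|\le C$. Put $\chi:=\zeta/\ee$. Then $c\le\int\chi s_\ell\le\int_0^\infty xe^{-x}dx=1$.\medskip

{\sc Step 1:} Two solutions of the heat equation.\medskip

For $0\le u\le L^2$, consider
\[
h^1_u:=P^\ell_u\chi,\qquad h^2_u:=e^{-\delta_\ell u}s_\ell-\beta L^3P^\ell_u\chi .
\]
Both vanish at $0$ and at $\ell$, and we extend them by $0$ beyond $\ell$. Lemma~\ref{lem:heat} gives
\[
cL^{-3}s_\ell\le P^\ell_{L^2}\chi\le CL^{-3}s_\ell,\qquad|\partial_xP^\ell_u\chi(\ell-)|\le CL^{-3}.
\]
Since $e^{-\delta_\ell u}\ge c$, we can fix an absolute constant $\beta>0$ such that
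\[
h^2_{L^2}\ge0\qquad\text{and}\qquad\partial_xh^2_u(\ell-)\le0\ \text{ for all }u\le L^2 .
\]
The second property also holds for $h^1$, which is nonnegative. Both functions and their first derivatives in $x$ are bounded by $CL^3$.\medskip

{\sc Step 2:} The noise is small.\medskip

For $h=h^1$ or $h^2$, apply Lemma~\ref{lem:lin} to $H_t:=\ee\,h_{L^2-t}$. The integral term vanishes by~\eqref{eq:tilt}. Stop the martingale $M$ at time $L^2$, or as soon as one of the bounds $\Sigma(\ee)\le N^{1+\eps}$, $m\le N^{3\eps}$, $J\le NL^3$ fails. Before that time,
\[
\Sigma\big(H^2+(\partial_xH)^2\big)\le CL^6e^\ell\,\Sigma(\ee)\le CL^6N^{2-\kappa+\eps}.
\]
The stopped martingale thus has variance at most $CL^9N^{2-\kappa+7\eps}$. By Chebyshev's inequality, it is smaller than $N^{1-\kappa/4}$ in absolute value outside a negligible event. By Lemmas~\ref{lem:mass} and~\ref{lem:extent}, outside a negligible event there is no early stopping and $m_{L^2}\ge N^{-\eps}$. Therefore
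\begin{equation}\label{eq:approx}
m_{L^2}\Sigma_{L^2}(\ee h_0)\ge\Sigma_0(\ee h_{L^2})-N^{1-\kappa/5}m_{L^2}.
\end{equation}

{\sc Step 3:} Conclusion.\medskip

For $h=h^1$, the left-hand side of~\eqref{eq:approx} is at most $Nm_{L^2}$, and $\Sigma_0(\ee h^1_{L^2})\ge cL^{-3}B_0$. This gives the first inequality of~\eqref{eq:bulk}.

For $h=h^2$, we obtain
\[
B_{L^2}\ge m_{L^2}\big(\beta L^3\Sigma_{L^2}(\zeta)-N^{1-\kappa/5}\big).
\]
Outside a negligible event, $V_{L^2}>v_0$. As $\psi\le v_0/2$ on $[0,1/25]$, at least $Nv_0/2$ particles are then above $1/25$. By Lemma~\ref{lem:extent}, at most $N^{1+\eps}e^{1-\ell/2}=o(N)$ are above $\ell/2-1$. Hence $\Sigma_{L^2}(\zeta)\ge Nv_0/4$, which gives the second inequality. The resulting constant $c_1$ does not depend on $\kappa$.\qed

\section{Proof of Proposition~\ref{pro:tip}}\label{app:tip}

Let $\ell$ and $B$ be as in Proposition~\ref{pro:bulk}, with $\kappa$ to be chosen. For a level $b\in[L,(1+\kappa)L]$, define
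\[
\sigma_b:=\inf\{t:X^*_t\ge b\},\qquad Z_t:=m_t\Sigma_t(w_b),\qquad t_j:=jL^2 .
\]

{\sc Step 1:} A first moment bound.\medskip

Let $\varphi\ge0$ be smooth with compact support in $(0,b)$. By Lemma~\ref{lem:lin}, the process $m_t\Sigma_t(\ee P^b_{L^2-t}\varphi)$ stopped at $\sigma_b$ is a nonnegative local martingale. Let $(\mathcal F_t)$ be the natural filtration. Using~\eqref{eq:heat} and the Markov property, we get
\begin{equation}\label{eq:first}
\E\big[m_{t_j}\Sigma_{t_j}(\ee\varphi)\un_{\sigma_b>t_j}\,\big|\,\mathcal F_{t_{j-1}}\big]
\le CL^{-3}Z_{t_{j-1}}\int_0^b\varphi s_b .
\end{equation}
This is an inequality between measures on $(0,b)$, so it extends to all Borel functions $\varphi\ge0$.\medskip

{\sc Step 2:} The bulk carries a fixed fraction of the weight.\medskip

Let $G_0:=\{B_0>0,\ Z_0\le NB_0\}$. For $j\ge1$, let $G_j$ be the intersection of $G_{j-1}$, of $\{\sigma_b>t_j\}$, and of the event
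\begin{equation}\label{eq:Gj}
c_1B_{t_{j-1}}\le NL^3m_{t_j}\le B_{t_j}/c_1 .
\end{equation}
On $G_j$, put $R_j:=Z_{t_j}/B_{t_j}$.

For $x\le(1-2\kappa)L$ we have $b-x\le3(\ell-x)$, so $s_b\le5s_\ell$ there by~\eqref{eq:sine}. The remaining part $\varphi:=s_b\un_{x>(1-2\kappa)L}$ satisfies $\int\varphi s_b\le9\kappa^3L^3$. Since $B_{t_j}\ge c_1^2B_{t_{j-1}}$ on $G_j$, we have on this event
\[
R_j\le5+\frac{m_{t_j}\Sigma_{t_j}(\ee\varphi)}{c_1^2B_{t_{j-1}}}.
\]
By~\eqref{eq:first}, for every initial configuration,
\[
\E[R_j\un_{G_j}]\le5+Cc_1^{-2}\kappa^3\,\E[R_{j-1}\un_{G_{j-1}}].
\]
Neither $C$ nor $c_1$ depends on $\kappa$. We now fix $\kappa$ so small that $Cc_1^{-2}\kappa^3\le1/2$. With $n:=\lceil2L\rceil$, this gives
\[
\E[R_n\un_{G_n}]\le10+2^{-n}N\le11 .
\]

{\sc Step 3:} A tail bound.\medskip

Let $y<b$. On $G_{n+1}$, by~\eqref{eq:Gj},
\[
\un\{X^*_{t_{n+1}}\ge y\}\le\Sigma_{t_{n+1}}(\un_{[y,b)})
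\le\frac{NL^3}{c_1B_{t_n}}\,m_{t_{n+1}}\Sigma_{t_{n+1}}(\un_{[y,b)}).
\]
Apply~\eqref{eq:first} to $\varphi=\un_{[y,b)}/\ee$, for which $\int\varphi s_b\le(b-y)e^{-y}$. Together with Step~2, this shows that
\[
\P\big(\{X^*_{t_{n+1}}\ge y\}\cap G_{n+1}\big)\le CN(b-y)e^{-y}.
\]
The complement of $G_0$ is negligible, since $B_0\ge c_1NL^3$ and $Z_0\le L\,\Sigma_0(\ee)\le LN^{5/4}$ outside a negligible event. The failure of~\eqref{eq:Gj} for some $j\le n+1$ is negligible too. As $t_{n+1}\le3L^3$, shift invariance yields, for some $a>0$,
\begin{equation}\label{eq:tail}
\Pb(X^*_0\ge y)\le CN(b-y)e^{-y}+\Pb(\sigma_b\le3L^3)+N^{-a}.
\end{equation}

{\sc Step 4:} Lowering the level $b$.\medskip

First take $b=(1+\kappa)L$. By Lemma~\ref{lem:extent} with $\eps=\kappa/2$, the event $\{\sigma_b\le3L^3\}$ is negligible. Let $b':=L+7\log L$. Then~\eqref{eq:tail} gives
\[
\Pb(X^*_0\ge b'-2)\le CL^{-6}.
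\]
A particle that is at or above $b'$ at time $\sigma_{b'}$ stays above $b'-2$ for one unit of time with probability at least $c$. If it does, then $X^*_k\ge b'-2$ for an integer $k\le\sigma_{b'}+1$. Summing over $k$, we get
\[
\Pb(\sigma_{b'}\le3L^3)\le CL^3\cdot L^{-6}=CL^{-3}.
\]
Finally, apply~\eqref{eq:tail} with $b=b'$ and $y=\ell_N+\log\log L$. Then $b-y\le4\log L$ and $Ne^{-y}=1/(L^3\log L)$, so that $\Pb(X^*_0\ge y)\le CL^{-3}$.\qed

\end{document}
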